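\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CPbar{\overline{\mathbb{CP}}{}^2}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Exotic $\R^4$'s and Mazur manifolds without Stein structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An obstruction is found to the existence of Stein structures on open 4-manifolds. It comes from Khovanov homology, applies to Stein structures of infinite type, and can be nonzero on contractible open subsets of $\C^2$. As a consequence, $\C^2$ contains an open subset homeomorphic to $\R^4$ that is not diffeomorphic to any Stein surface. It also contains a contractible, strictly pseudoconvex domain whose mirror image cannot be isotoped to a domain of holomorphy, however wild. Thus, Eliashberg's characterization of Stein manifolds in higher dimensions fails even for contractible open 4-manifolds. The main theorem states that the Khovanov class of a nullhomologous surface in a simply connected Stein surface is the same for all smooth embeddings of the latter in $S^4$.
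\end{abstract}
\maketitle

\section{Introduction}

Eliashberg \cite{E}, \cite{CE} proved that for $n>2$, an almost-complex open $2n$-manifold admits a Stein structure exactly when it can be built from handles of index at most $n$. When $n=2$, his construction also needs a condition on the framings of the 2-handles. Gompf showed that this condition can be discarded if one works up to homeomorphism \cite{Ann}. He later reduced the ambient version of the smooth problem to the abstract one \cite[Theorem~1.1]{G}. In particular, a contractible open subset of $\C^2$ is smoothly isotopic to a domain of holomorphy if and only if it admits some Stein structure inducing its orientation. He deduced that uncountably many exotic $\R^4$'s occur as domains of holomorphy. This leaves the question of whether the framing condition is ever a real restriction on a contractible open manifold. For example, is every open subset of $\C^2$ homeomorphic to $\R^4$ isotopic to a domain of holomorphy?

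The known obstructions do not reach these questions. Taylor \cite{T} found exotic $\R^4$'s that require 3-handles, but his invariant vanishes on subsets of $\C^2$. The adjunction inequality \cite{LM} needs nontrivial second homology, in the manifold or in a cover. Mark and Tosun \cite{MT} found a compact, contractible 4-manifold that is not a Stein domain, and there has been recent work in the same direction \cite{ACM}, \cite{Ca}. Those arguments study contact structures on the given boundary. The interior of the manifold could still have a Stein structure with infinitely many critical points, whose level sets are unknown 3-manifolds. This possibility must be taken seriously, since every Stein exotic $\R^4$ is of that kind. The present paper gives an obstruction that requires no knowledge of the level sets.

\begin{thm}\label{R4}
There is an open subset of $\C^2$ that is homeomorphic to $\R^4$ but is not diffeomorphic to any Stein surface, with either orientation.
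\end{thm}

Recall that a {\em Mazur manifold} is a compact, contractible 4-manifold with one handle of each index 0, 1 and 2.

\begin{thm}\label{Mazur}
There is a Mazur manifold $M$ such that $-M$ is a Stein domain in $\C^2$, but $\Int M$ admits no Stein structure inducing its orientation. The interior of the boundary sum $M\natural(-M)$ admits no Stein structure with either orientation.
\end{thm}

\noindent Thus, reflecting a contractible, strictly pseudoconvex domain in a real hyperplane of $\C^2$ can produce an open set that is not isotopic to any domain of holomorphy. The manifold $M$ is explicit: it is the exterior of a ribbon disk for the knot $9_{46}$, with a 2-handle attached to a meridian. It has no 3-handles, so it is the framing condition that fails, and it fails for every handle decomposition of $\Int M$, finite or infinite. The phenomenon also spreads to other open sets.

\begin{cor}\label{all}
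Every simply connected open subset of $\C^2$ is homeomorphic to another one that is not diffeomorphic to any Stein surface.
\end{cor}

The obstruction is Theorem~\ref{main}, stated in Section~\ref{principle}. It says that Khovanov homology cannot distinguish two smooth embeddings of a simply connected Stein surface in $S^4$. Section~\ref{apps} deduces the above results by producing embeddings that it does distinguish. The input is a pair of slice disks studied by Sundberg and Swann \cite{SS} and Hayden and Sundberg \cite{HS}. We transfer these to a contractible manifold by blowing up and down, using work of Ren and Willis \cite{RW}. Nahm \cite{Na} has previously blown up such disks to distinguish exotic Mazur manifolds.

The rest of the paper proves Theorem~\ref{main}, without gauge theory. The link to Stein geometry is Ng's bound on the Thurston--Bennequin invariant \cite{Ng}, applied to cables of the attaching link as in the handle formula of Manolescu and Neithalath \cite{MN}. The closest earlier results are those of Ren and Willis \cite{RW}, who applied Ng's bound to cables to prove vanishing of certain skein lasagna modules, and of Lambert-Cole \cite{LC}, who derived the adjunction inequality from Khovanov homology. For our purposes Ng's bound is too weak, by exactly the number of strands in the cable. The main new step recovers this loss on the symmetric part of a deformed homology of the cable. Section~\ref{back} reviews the deformation, which is due to Batson and Seed \cite{BS}. Section~\ref{twist} proves the required property of the full twist, and Section~\ref{proof} completes the proof.

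Manifolds and embeddings are smooth unless otherwise stated, and embeddings need not be proper. A Stein surface is an open manifold, and carries its complex orientation. Khovanov homology is taken with coefficients in $\C$.

\section{Re-embedding Stein surfaces}\label{principle}

Let $V$ be an oriented 4-manifold and $B\subset V$ a closed 4-ball. Let $\Sigma\subset V-\Int B$ be a compact, oriented surface whose boundary is a link $L\subset\partial B$. For any embedding $e\co V\to S^4$, the complement of $e(\Int B)$ is a 4-ball. We orient this ball so that its oriented boundary is $\partial B$. (This is opposite to the orientation it would inherit from $V$.) Then $e(\Sigma)$ is a cobordism from the empty link to $L$, so it determines a class
$$[e\Sigma]\in\Kh(L),$$
well-defined up to sign \cite{J}, \cite{BN}. The class does not depend on how the ball is parametrized rel boundary \cite[Lemma~4.7]{MWW}.

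\begin{thm}\label{main}
Let $V$ be a simply connected Stein surface, and suppose that $\Sigma$ represents $0$ in $H_2(V,B;\Z)$. Then $[e_1\Sigma]=\pm[e_2\Sigma]$ for any two smooth embeddings $e_1,e_2\co V\to S^4$.
\end{thm}

\noindent The embeddings need have no relation to the complex structure. The orientation is essential, since we will see that the theorem is false for $-V$.

The following observation is the model for the proof. Suppose two connected surfaces in $B^4$ have the same boundary $T$ and Euler characteristic $\chi$. With suitable signs, their classes agree in Lee homology \cite{R2}. If they differ in Khovanov homology, their difference is then hit by a differential in the Lee spectral sequence. This comes from bidegree $(i,j)=(-1,\chi-4r)$ for some $r\ge1$. Ng \cite{Ng} proved that $\Kh^{i,j}(T)=0$ whenever $j-i$ is less than $tb$ of a Legendrian representative of $T$. Hence
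\begin{equation}\label{model}
\text{if the classes differ up to sign, then } tb(T)\le\chi-3 .
\end{equation}
In Theorem~\ref{main}, the two surfaces will be the images of the part of $\Sigma$ running over the 2-handles of a Stein domain. If there are $n$ such sheets, the framing condition makes their boundary behave like a Legendrian link with $tb=\chi$, except for a negative full twist that costs $n$. We will show that the twist is harmless for classes that are symmetric under permutation of the sheets and that survive the Batson--Seed deformation.

\section{Applications}\label{apps}

Let $K\subset S^3$ be a knot bounding disks $D_1,D_2\subset B^4$, and suppose there is a linear functional $x$ on $\Kh(K)$ with
\begin{equation}\label{disks}
x([D_1])\ne0,\qquad x([D_2])=0.
\end{equation}
We take $x$ to be supported in the bidegree of these classes. One of the two mirror images of $9_{46}$ has this property \cite{SS}, \cite[Section~3]{HS}. Let $D_0$ be any slice disk for $K$. Define $M$ by attaching a 2-handle to the exterior of $D_0$ along a meridian, with framing $+2$. Framing 0 would give back $B^4$, so $M$ is contractible. Let $X$ be obtained from a 4-ball $B_0$ by attaching a 0-framed 2-handle along $K$.

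\begin{prop}\label{example}
There is an embedding $M\subset\Int X$ with simply connected complement, and there are embeddings $f_1,f_2\co X\to S^4$, such that
\begin{itemize}
\item[a)] the closed complement of $f_i(X)$ is the exterior of $D_i$, glued to $X$ in the usual way, and
\item[b)] $[f_1\Sigma]\ne\pm[f_2\Sigma]$ for some ball $B\subset\Int M$ and surface $\Sigma\subset \Int M-\Int B$ with boundary in $\partial B$.
\end{itemize}
\end{prop}

The proof uses the skein lasagna module $\cS(Y)$ of a closed, oriented 4-manifold \cite{MWW}, with the conventions of \cite{RW}. It is spanned by surfaces in the complement of finitely many input balls, where the boundary link on each ball is labeled by a linear functional on its Khovanov homology. The defining relation replaces the part of such a surface inside any ball by a single input, labeled using the cobordism map. Framings only shift gradings, and we ignore them.

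\begin{proof}
Let $B'\subset B_0$ be a smaller concentric ball, disjoint from $D_0\subset B_0$. Extend the core of the 2-handle radially to a disk $\Delta$ bounded by $K\subset\partial B'$. The disks $D_i$ determine embeddings $e_i\co X\to S^4$ with $[e_i\Delta]=\pm[D_i]$. We orient $S^4$ so that $e_i$ preserves orientation.

The union of $D_0$ and the core is a sphere in $X$ with trivial normal bundle. Take this sphere and a parallel copy, and blow up a point of each inside the 2-handle. Their proper transforms are disjoint spheres $S,S'\subset X\#2\CPbar$ of square $-1$. Blowing down $S$ and $S'$ gives the result of Gluck twists on the two parallel spheres. The Gluck twist has order 2, so this manifold is diffeomorphic to $X$ rel boundary. Likewise, $e_i$ extends to an embedding of $X\#2\CPbar$ in $Y=S^4\#2\CPbar$, and blowing down the images of $S$ and $S'$ gives $S^4$ again. We obtain embeddings $f_i\co X\to S^4$ satisfying (a).

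Let $Z$ be a regular neighborhood of $B_0\cup S\cup S'$. It is obtained from $B_0$ by attaching $-1$-framed handles along two parallel copies of $K$. View $B_0$ as the exterior of $D_0$ with a 0-framed handle added. Then the copies of $K$ are meridians of the attaching circle of this handle, and blowing down $S$ and $S'$ raises its framing to $+2$. Thus, $Z$ blows down to a copy of $M$ in $X$. The complement of $Z$ is obtained from the simply connected manifold $(X\#2\CPbar)-B_0$ by deleting two disks. Their meridians bound in the two original exceptional spheres, so the complement is simply connected.

Let $F\subset Z$ be the proper transform of $\Delta$, perturbed to be transverse to $S\cup S'$. Let $z_i\in\cS(Y)$ be represented by the image of $F$, with the label $x$ on $\partial B'$. We claim that $z_1\ne0$ and $z_2=0$. Ren and Willis define a functional on $\cS(Y)$ that yields cobordism maps for surfaces in such blowups \cite[Section~6.11]{RW}. On a disk blown up at a point, their map agrees up to sign with the map of the original disk; see also \cite[Remark~3.2]{Na}. The functional therefore sends $z_1$ to $\pm x([D_1])\ne0$. For $z_2$, enlarge the input ball to the complement in $S^4$ of a small ball containing the blown up points. The new input link is an unknot. Its label is determined by the values of $x$ on $D_2$ and on $D_2$ with a dot. The first vanishes by (\ref{disks}), and the second vanishes by degree.

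Now let $N\subset Z$ be the union of $B'$, tubular neighborhoods of $S$ and $S'$, and two thickened arcs in $Z-F$ joining these three pieces. This blows down to a ball $B\subset M$. Set $\Sigma=F-\Int N$. For each $i$, the complement of the image of $\Int N$ in $Y$ is a 4-ball containing $f_i(\Sigma)$. We may replace this ball by an input labeled $[f_i\Sigma]$. Thus, $z_i$ corresponds under a diffeomorphism $Y\approx N\cup B^4$ to an element depending linearly on $[f_i\Sigma]$, and not otherwise on $i$. Since only one $z_i$ vanishes, (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Mazur}]
Theorem~\ref{main} and Proposition~\ref{example} show that $\Int M$ is not Stein, for any $K$ satisfying (\ref{disks}) and any $D_0$. Each $f_i|M$ extends to an embedding of $M\natural(-M)$, by placing $-M$ in a ball in the complement. Thus, the interior of this sum is not Stein either, and it has an orientation-reversing diffeomorphism.

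Now take $K$ to be the above version of $9_{46}$. One of $K$ and its mirror has a Legendrian representative with $tb=-1$ that bounds a decomposable Lagrangian disk, with two minima and one saddle \cite{Ch}. By (\ref{model}), it must be the mirror. Let $D_0$ be the mirror image of that disk. Its exterior has two 1-handles and one 2-handle, and the additional 2-handle of $M$ cancels a 1-handle. Hence, $M$ is a Mazur manifold. Decomposable Lagrangian disks are regular \cite{CET}, so $B^4$ is obtained from a Weinstein structure on the exterior of the Lagrangian disk by attaching a Weinstein 2-handle along a meridian, with smooth framing 0. Adding two zig-zags to the attaching circle changes the framing to $-2$, exhibiting $-M$ as a Stein domain. Since $-M$ is contractible and embeds smoothly in $\C^2$, it has an embedding whose image is a Stein domain \cite[Corollary~3.1]{G}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{R4}]
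The manifold $Q=X-\Int M$ is simply connected, and its inclusion in $X$ induces isomorphisms on $H_2$, both absolute and relative to $\partial X$. The cocore of the 2-handle of $X$ is therefore homologous to an immersed disk in $Q$. After adding local double points, we can assume this disk induces the 0-framing on its boundary and has self-intersection number 0. The generator of $H_2(Q)$ is represented by a framed immersed sphere with self-intersection number 0, meeting the disk algebraically once. By Freedman's embedding theorem \cite[Section~5.1]{FQ}, $Q$ contains a flat topological 2-handle $h$ attached to $\partial X$ along the 0-framed meridian of $K$.

By Proposition~\ref{example}(a), the closed complement of $f_1(X)$ together with $f_1(h)$ is a flat topological 4-ball in $S^4$. By the topological Schoenflies theorem, the closure $X_0$ of $X-h$ is then homeomorphic to $B^4$. Its interior is an open subset of $X$ containing $M$. Form $X_0\natural(-X_0)$ along the smooth part of the boundary, and let $R$ be its interior. Then $R$ is homeomorphic to $\R^4$ and has an orientation-reversing diffeomorphism. Each $f_i$ gives an embedding of $R$ in $S^4$, hence in $\C^2$. By Theorem~\ref{main} and Proposition~\ref{example}(b), $R$ has no Stein structure.
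\end{proof}

\begin{proof}[Proof of Corollary~\ref{all}]
From the given set $U$, delete an open tubular neighborhood of a proper ray. The remaining manifold $U_0$ has boundary $\R^3$ and interior diffeomorphic to $U$. The interior of $U_0\natural X_0\natural(-X_0)$ is homeomorphic to $U$, and the previous proof applies to it with either orientation.
\end{proof}

We have not controlled the handles of $R$, so the following combination of our two theorems remains open.

\begin{ques}
Is there an exotic $\R^4$ that has a handle decomposition without 3- or 4-handles, but no Stein structure?
\end{ques}

\section{Background: degrees, weights and annuli}\label{back}

We use Bar-Natan's categories of crossingless tangles and dotted cobordisms \cite{BN} over $\C[t]$, where two dots equal $t$. A circle is assigned the algebra $\C[t][X]/(X^2-t)$. Setting $t=0$ gives Khovanov homology, and setting $t=1$ gives Lee homology. Complexes are formed from unoriented diagrams. Besides the homological degree, they have a grading that we simply call the {\em degree}. The labels $1$ and $X$ have degrees $+1$ and $-1$, the variable $t$ has degree $-4$, and no shifts are applied to the resolutions. Differentials then have degree $-1$, and the second and third Reidemeister moves have degree 0. For an oriented diagram, the degree is $j-i$ minus the writhe. Ng's bound thus says that for a diagram of a Legendrian link with components $L_a$, the Khovanov homology lies in degrees at least
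\begin{equation}\label{Ng}
\textstyle\sum_a\big(tb(L_a)-w(L_a)\big),
\end{equation}
where $w(L_a)$ counts the self-crossings of $L_a$ with signs.

Lee homology has a basis indexed by the orientations of the link, lying in homological degrees of a single parity \cite{Lee}. The basis vectors are the simultaneous eigenvectors of the dots. When they are suitably normalized, the map of a cobordism $S$ without closed components has entry $\pm2^{-\chi(S)/2}$ between orientations that extend over $S$, and all other entries vanish \cite{R1}, \cite{R2}.

Next we recall the deformation of Batson and Seed \cite{BS}. We use the version for tangles due to Gujral and Levine \cite{GL}, with variable weights as in \cite{GH}. Assign to each component of a diagram a {\em weight}, either 0 or a variable of degree 0 and homological degree 2. Shade the diagram as a checkerboard. At an endpoint $p$ of a tangle, let $\eta(p)=\pm1$ according to whether the region following $p$ counterclockwise is shaded. At each crossing, add to the usual saddle map the backward saddle multiplied by $\eta\cdot(y_{\rm over}-y_{\rm under})$. Here $\eta$ is the sign at the two ends of the overstrand, and the $y$'s are the weights. By neck-cutting, the new differential has square
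$$\textstyle\sum_p\eta(p)\,y_pX_p,$$
where $y_p$ is the weight and $X_p$ is a dot at $p$. This formula is preserved under gluing of tangles, so a link diagram gives a chain complex. There is a {\em crossing change map} of degree 0, which is the identity on one chosen resolution of the crossing and multiplication by $\pm(y_{\rm over}-y_{\rm under})$ on the other. It becomes an isomorphism when this difference is inverted. By Gaussian elimination, a weighted link complex is homotopy equivalent to a free complex generated by the unweighted Khovanov homology. We call such a reduced complex a {\em minimal model}.

The next two lemmas are versions over $\C[t]$ of results in \cite{GL}.

\begin{lem}\label{lift}
A link cobordism with a weight on each component induces a map of weighted complexes, invariant under isotopy up to sign and homotopy. It reduces to the usual map when the weights are set to $0$.
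\end{lem}

\begin{proof}
Morse moves commute with the weighted differential as they stand. For two tangle diagrams with the same weighted ends, the morphisms between their complexes form a chain complex. Up to a shift, it is the weighted complex of the link formed by one diagram and the mirror of the other. For the two sides of a Reidemeister move, or the two ends of a movie move, this link is an unlink. Its unweighted homology is concentrated in homological degree 0. Since the weights have homological degree 2, induction on polynomial degree shows that each unweighted chain map of homological degree 0 lifts, uniquely up to homotopy. The lemma follows from the unweighted case \cite{BN}.
\end{proof}

\noindent The proof also shows that any map between the two sides of a Reidemeister move, with the same degree as the move, is homotopic to a multiple of it by a polynomial in the weights.

\begin{lem}\label{torsion}
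Let $S_1,S_2\subset B^4$ be oriented surfaces without closed components that have the same boundary and are abstractly diffeomorphic rel boundary. Give the components independent variables as weights, and let $c_1,c_2$ be the resulting weighted classes. Then, for a suitable choice of signs, $c_1-c_2$ is annihilated by a power of $t$.
\end{lem}

\begin{proof}
The classes are homogeneous of the same degree, so it suffices to prove that they agree when $t=1$. First invert all nonzero polynomials in the weights. Order the components, and change crossings throughout movies of $S_1$ and $S_2$ so that earlier components always pass over later ones. By the preceding remark, the crossing change isomorphisms commute with each step of a movie, up to a nonzero scalar. The components of the new surfaces lie at different heights, so they can be slid apart. Thus, an isomorphism depending only on the boundary sends $c_i$ to a multiple of the tensor product of the Lee classes of the components of $S_i$.

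A connected surface has only two orientations, and the relative sign of the two terms of its class is fixed by its degree mod 4. Its Lee class is therefore determined up to sign by its boundary and Euler characteristic. Hence, $c_1=\lambda c_2$ for a rational function $\lambda$ of the weights. Before localization, the weighted Lee homology is a free module, since its minimal model lies in homological degrees of one parity. Each $c_i$ is homogeneous and has nonzero reduction modulo the weights, so it is part of a basis. Thus, $\lambda$ is constant, and the formula for the unweighted entries gives $\lambda=\pm1$.
\end{proof}

Finally, for a diagram in an annulus, write the degree of a generator as $k+s$. Here $k$ is contributed by the essential circles and $s$ by the inessential ones. Set $t=0$. Cobordism maps do not increase $k$, and keeping only the terms that preserve $k$ defines the {\em annular functor} \cite{APS}. We need one standard fact about it; see \cite{GLW}. Every object of the Bar-Natan category of the annulus is a sum of shifted objects with only essential circles. Morphisms between the latter objects have degree at most 0. Modulo those of negative degree, they form the Temperley--Lieb category with loop value 2. This category is semisimple, and the annular functor factors through it faithfully.

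\section{The full twist}\label{twist}

Consider braids on $n$ strands with weights $y_1,\dots,y_n$. Let $P=\C[y_1,\dots,y_n]$, and let $\cH_n$ be its quotient by the symmetric polynomials with zero constant term. Write $\sigma_i$ for the positive generators, $u_i$ for the turnback resolution of $\sigma_i$, and $\Theta$ for the negative full twist. We use the same symbol for a braid word and its weighted complex, and place the identity resolution in homological degree 0.

\begin{lem}\label{range}
\begin{itemize}
\item[a)] The Khovanov homology of the closure of $\Theta^{\pm1}$ lies in degrees at most $n$.
\item[b)] The unweighted annular homology of the closure of $\Theta$ lies in the range $|k|-n\le s\le0$.
\end{itemize}
\end{lem}

\begin{proof}
Call a tangle diagram {\em layered} if it consists of straight chords of a disk at different heights. We claim that its unweighted complex is an iterated extension of unshifted crossingless tangles without circles. If there are crossings, we can reorder the heights, without changing the diagram, so that two crossing chords have adjacent heights. Resolve their crossing. Each resolution yields two disjoint arcs in one layer. These can be straightened by second and third Reidemeister moves, giving a layered diagram with fewer crossings. The claim follows by induction. A half twist is layered, and the closure of a product of two crossingless $n$-strand tangles without circles has at most $n$ components. This proves (a) and the inequality $|s|+|k|\le n$.

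By duality, it remains to prove that the annular homology $H_s(\beta)$ of the closure of a positive braid $\beta$ vanishes for $s<0$. We induct on its length. The complex of $\sigma_iu_i$ is equivalent to $u_i$ with its degree raised by 1, so there are exact sequences
\begin{gather*}
H_{s+1}(\beta)\to H_s(\beta u_i)\to H_s(\beta\sigma_i),\\
H_{s-1}(\beta u_i)\to H_s(\beta\sigma_i^2)\to H_s(\beta\sigma_i).
\end{gather*}
Thus, the assertion for $\beta$ and $\beta\sigma_i$ implies it for $\beta\sigma_i^2$. By \cite[Theorem~1.1]{GP}, braid relations and cyclic permutations change any positive word into one that either contains a square or has no repeated letter. We are reduced to $\beta=\sigma_1\cdots\sigma_{r-1}$, a case also computed in \cite{GLW}.

The resolutions of this closure correspond to ordered partitions of $r$. Each part is a single circle, which is essential exactly when the part is odd. The differential merges adjacent parts. Consider the commutative algebra $\C[u,v_+,v_-]/(v_+^2,v_-^2)$, where $u$ has length 2 and $v_\pm$ have length 1. Identify the labels $1,X$ on a part of size $2a$ with $u^a,u^{a-1}v_+v_-$, and the labels on a part of size $2a+1$ with $u^av_\pm$. The annular merge maps become multiplication, so the complex is the length $r$ part of the reduced bar complex of the algebra. Here $s$ is the number of parts minus the total exponent of $v_\pm$. The bar homology is a divided power algebra on $v_\pm$ tensored with an exterior algebra on $u$, so $s$ is 0 or 1.
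\end{proof}

The {\em leading coefficient} of a degree 0 map between complexes of braid words is the coefficient, in $P$, of the identity cobordism between their identity resolutions. It is multiplicative and invariant under homotopy, since all other resolutions contain turnbacks.

\begin{lem}\label{unique}
Suppose $\beta^{-1}\beta'$ represents the identity or $\Theta^{-1}$. Then a degree $0$ map $\beta\to\beta'$ of weighted complexes is determined up to homotopy by its leading coefficient. The same holds over any localization of $P$.
\end{lem}

\begin{proof}
The complex of maps is that of the closure of $\beta^{-1}\beta'$, with degree lowered by $n$. By Lemma~\ref{range}(a), its minimal model lies in degrees at most 0. Its homology in degree 0 is therefore a submodule of a free $P$-module, so we may pass to the field of fractions. There, crossing changes reduce us to $\beta=\beta'=1$, where the statement is clear.
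\end{proof}

Changing $\binom n2$ crossings of $\Theta$ gives the trivial braid. Choose each crossing change map to be the identity on the turnback resolution. We obtain a map
$$\Psi\co\Theta\to1$$
whose leading coefficient is $\pm\prod_{a<b}(y_a-y_b)$.

For $\beta=1$ or $\Theta$, we define an operator $\gamma_i$ on the closure of $\beta$ in the Bar-Natan category of the annulus. It is the composite
\begin{equation}\label{gamma}
\beta\to\beta\sigma_i\sigma_i^{-1}\to\sigma_i\beta\sigma_i^{-1}\to\beta\sigma_i^{-1}\sigma_i\to\beta,
\end{equation}
followed by the interchange of $y_i$ and $y_{i+1}$. The third arrow carries $\sigma_i$ around the annulus. The others are the homotopy equivalences with leading coefficient 1. Lemma~\ref{unique} shows that $\Psi\gamma_i\simeq-\gamma_i\Psi$.

Let $E_i$ be the cobordism that caps off the $i^{\rm th}$ and $(i+1)^{\rm st}$ circles by an annulus and then recreates them by another. It satisfies $E_i^2=2E_i$. When $\beta=1$, the formulas for the second Reidemeister move show that (\ref{gamma}) equals $1\pm E_i$. It is invertible over $\Z$, so it equals $1-E_i$; compare \cite{GLW}. Thus, for $\beta=1$ the operators $\gamma_i$ define an action of $S_n$.

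For $\beta=\Theta$ we will not need any relations, so we let $\Gamma$ be the free group on the $\gamma_i$. A {\em trivial factor} of a $\Gamma$-module is a nonzero subquotient with trivial action. Suppose $\Gamma$ acts on a complex, up to homotopy, through a finite-dimensional algebra. Then there is an element $\varepsilon\in\C\Gamma$ of augmentation 1 that acts idempotently, such that a finite-dimensional module $N$ over that algebra has a trivial factor exactly when $\varepsilon N\ne0$. (Take a primitive idempotent belonging to the trivial module. If the augmentation does not factor through the algebra, take $\varepsilon$ to act as 0.) We call $\varepsilon$ a {\em symmetrizer}.

\begin{prop}\label{key}
In the weighted annular homology of the closure of $\Theta$, with coefficients in $\cH_n$, all trivial factors have $s=0$.
\end{prop}

We will prove that $\Psi$ identifies the symmetric part for $\Theta$ with the antisymmetric part for the identity braid. This is what one expects from the correspondence between the full twist and $\mathcal O(1)$ on the Hilbert scheme \cite{GNR}; see \cite{GH}, \cite{GHMN} for related results on triply graded homology. The use of depth in the proof is in the spirit of \cite{BKR}.

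\begin{proof}
Let $J_n$ be the mapping cone of the closure of $\Psi$. Let $\gamma_i$ act on it, using $-\gamma_i$ on the target and a homotopy as above. It suffices to show that
\begin{equation}\label{cone}
\text{the annular homology of $J_n$ over $P$ has no trivial factors.}
\end{equation}
To see this, regard the annular complex of $J_n$ as a finitely generated, graded, free complex over $P^{S_n}$. Its grading-preserving endomorphisms form a finite-dimensional algebra, so it has a symmetrizer $\varepsilon$. By (\ref{cone}), the summand $\varepsilon J_n$ is contractible, and it remains so when $P$ is replaced by $\cH_n$. The long exact sequence then gives the proposition, since the closure of the identity braid has $s=0$.

We prove (\ref{cone}) by induction, the cases $n\le1$ being trivial. Let $H$ be the homology in question.

{\em Step 1: The $P^{S_n}$-module $\varepsilon H$ is supported on the line $y_1=\dots=y_n$.}
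Partition the strands into two or more consecutive blocks, and invert the product $\rho$ of the differences of weights in different blocks. Crossing changes identify $\Theta$ with the product of the negative full twists on the blocks. Normalize this equivalence to have leading coefficient 1. By Lemma~\ref{unique}, it commutes with each $\gamma_i$ that acts within a block, and it identifies $\Psi$ with $\pm\rho$ times the product of the maps $\Psi$ of the blocks. By induction and the K\"unneth formula, $H[\rho^{-1}]$ has no trivial factors for the group generated by these $\gamma_i$.

Now consider the fiber of $H$ over a point of $\C^n/S_n$ off the line. It is a sum of subspaces indexed by the points $p$ of the corresponding orbit. It is therefore induced from any one of them, $H_p$, viewed as a module over the stabilizer of $p$ in $\Gamma$. Choose $p$ so that its equal coordinates form consecutive blocks. Then $H_p$ is a quotient of $H[\rho^{-1}]$, so it has no trivial factors. Induction from a subgroup of finite index preserves semisimplicity over $\C$. By Frobenius reciprocity, the fiber has no trivial factors either, so $\varepsilon$ annihilates it.

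{\em Step 2: Locating $\varepsilon H$.}
Index the complex by $d=-s$, so that the differential raises $d$ by 1. By Lemma~\ref{range}(b), $J_n$ has a free model whose generators from $\Theta$ satisfy $0\le d\le n-|k|$, and whose generators from the identity braid have $d=1$. The minimal model of $\varepsilon J_n$ is thus a free complex in degrees $d\ge0$. Its cohomology is supported in codimension at least $n-1$. By the acyclicity lemma of Peskine and Szpiro \cite{PS}, the cohomology vanishes for $d<n-1$. For $n\ge3$, we conclude that $\varepsilon H$ is confined to
\begin{equation}\label{spots}
\begin{aligned}
&k=0,\quad d\in\{n-1,n\} &&\text{if $n$ is even,}\\
&k=\pm1,\quad d=n-1 &&\text{if $n$ is odd.}
\end{aligned}
\end{equation}
This also holds for $n=2$. In that case, the part of $H$ with $k=\pm2$ is $P/(y_1-y_2)$, on which $\gamma_1$ acts by $-1$.

{\em Step 3: Comparison with Lee homology.}
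Embed the annulus in the plane. There are $\Gamma$-equivariant spectral sequences from the annular homology of $J_n$ to its Khovanov homology, and from there to its Lee homology. All of these are weighted, and finite-dimensional in each homological degree. Differentials in the first sequence change $k$ and lower the degree by 1. Those in the second raise the degree by $4r-1$ for some $r\ge1$. No such differential connects two of the positions (\ref{spots}), so every trivial factor survives. It now suffices to show that the Lee homology of $J_n$ has none.

The weighted Lee homology of the closure of a pure braid is a sum of copies of $P$, one for each orientation. Crossing change maps commute with dots, so they preserve this splitting. Each of those comprising $\Psi$ has homological degree 2, and becomes invertible when the corresponding $y_a-y_b$ is inverted. Changing the crossing preserves the homological degree of a generator if the two strands are oriented in parallel, and otherwise raises it by 2. The map is therefore a nonzero constant times $y_a-y_b$ in the first case, and a nonzero constant in the second. An orientation divides the strands into two sets. On the corresponding summand, $\Psi$ is thus multiplication by the product of their Vandermonde determinants, up to a nonzero constant.

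In particular, $\Psi$ is injective, and we need only show that its image contains every $S_n$-antisymmetric class. The map $1-E_i$ fixes a Lee generator whose $i^{\rm th}$ and $(i+1)^{\rm st}$ strands are parallel, and otherwise interchanges their orientations. Take an orientation whose two sets are consecutive blocks. The corresponding component of an antisymmetric class is antisymmetric in each block of variables. It is then divisible by both determinants, so it lies in the image. The other components are translates of these under $S_n$, and the image is $S_n$-invariant. This proves (\ref{cone}).
\end{proof}

\section{Proof of the main theorem}\label{proof}

Let $V$, $B$ and $\Sigma$ be as in Theorem~\ref{main}. We first put $\Sigma$ in a standard position. This is the only place where the Stein structure is used.

\begin{lem}\label{position}
After an ambient isotopy of $B\cup\Sigma$, there is a ball $B^*\subset V$ containing $B$ in its interior, and a Legendrian link $\Lambda\cup O$ in $\partial B^*=S^3$, with the following properties.
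\begin{itemize}
\item[a)] $O$ is an unlink whose components have $tb=-1$. The components $\Lambda_j$ of $\Lambda$ bound disjoint disks in $V$, inducing the framings $tb(\Lambda_j)-1$.
\item[b)] $\Sigma$ contains an even number $n_j$ of parallel copies of the $j^{\rm th}$ disk, with alternating orientations. We call these copies {\em sheets}. The rest of $\Sigma$ lies in $B^*$, away from the disks.
\item[c)] The interiors of the sheets meet $B^*$ in disks whose total boundary $U$ consists of an even number of $0$-framed parallel copies of each component of $O$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a connected Stein domain $V_0\subset V$, a component of a sublevel set, containing $B\cup\Sigma$ in its interior. It is obtained from a 1-handlebody $V_1$ by attaching 2-handles along a Legendrian link $\Lambda$ in the tight contact structure on $\partial V_1$, with framings one less than the contact framings \cite{E}, \cite{Ann}. By transversality to the cocores, we can isotope $B$ into $V_1$ and arrange for $\Sigma$ to meet each 2-handle in parallel copies of its core. Since $V$ is obtained from $V_0$ without 3-handles, $H_2(V_0)\to H_2(V)$ is injective. The copies of each core therefore cancel algebraically, and we can order them so that their orientations alternate.

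Since $V$ is simply connected, the spine of $V_1$ is isotopic to a standard wedge of circles in a chart. Hence, there are 2-handles $h_l\subset V$ attached to $V_1$ that cancel its 1-handles. Their union with $V_1$ is a ball $B^*$, and $\partial V_1$ is 0-surgery on the unlink $O\subset\partial B^*$ formed by their belt circles. Make $O$ a standard Legendrian unlink. Contact $(+1)$-surgery on $O$ gives a tight structure on $\partial V_1$ \cite{DGS}, and such a structure is unique up to isotopy \cite{E2}. After isotoping the handles $h_l$, we can assume it is the given one. The attaching regions of the $h_l$ are then standard neighborhoods of Legendrian knots, so a contact isotopy moves them off $\Lambda$. Now $\Lambda\cup O$ is Legendrian in $S^3$. Finally, make the cores of the $h_l$ transverse to those of the 2-handles of $V_0$, and make the $h_l$ thin. The sheets then meet each $h_l$ in parallel copies of its cocore, proving (c).
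\end{proof}

Let $T=\Sigma\cap\partial B^*$, let $n=\sum n_j$, and let $m$ be the number of components of $U$. Choose a diagram $D$ of $\Lambda\cup U$ in which the blackboard framing of $\Lambda$ is its contact framing, and $U$ is a blackboard cable of $O$. Each component of $U$ then has writhe 0. Thicken each $\Lambda_j$ to an immersed annulus, and mark a box on it that is free of crossings. The link $T$ has a diagram $D_T$ with $n_j$ strands in the $j^{\rm th}$ annulus and a negative full twist $\Theta$ in each box.

A {\em pattern} $\tau$ is a closed 1-manifold in the disjoint union of the annuli that is nullhomologous mod 2. Substituting it for $\Lambda$ gives a diagram $D(\tau)$. If $\tau$ has only essential circles, then $D(\tau)$ represents the union of $U$ with Legendrian push-offs of the components of $\Lambda$. We can realize $U$ by Legendrian push-offs of the components of $O$ with positive full twists inserted, so that each component has $tb=-1$. By (\ref{Ng}),
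\begin{equation}\label{bound}
\Kh(D(\tau))\text{ lies in degrees}\ge-m\text{ if $\tau$ has only essential circles.}
\end{equation}

A cobordism between patterns induces a map on the homology of these diagrams, up to sign. We remove the ambiguity by using Lee generators, as in \cite{Sa}. For another construction of such cabling functors, see \cite{HRW}.

\begin{lem}\label{functor}
There is a $\C[t]$-linear, graded functor $G$ on the Bar-Natan category of patterns, such that $G(\tau)$ is isomorphic to the unweighted homology of $D(\tau)$ over $\C[t]$, and each cobordism acts by a nonzero multiple of its usual map. For patterns with fixed numbers of parallel strands outside the boxes, the isomorphisms can be chosen so that cobordisms inside the boxes act by exactly their usual planar maps.
\end{lem}

\begin{proof}
Since a dot is half of a handle, we need only consider undotted cobordisms. Orient each pattern and each cobordism as the boundary of its shaded region, with the edges of the annuli unshaded. Fix the orientation of $U$. Let $\ell(\tau)$ be the line spanned by the corresponding Lee generator of $D(\tau)$. Each step of a movie of a cobordism $W$ has a nonzero entry between these lines. Let $\ell(W)$ be the product of these entries. Movie moves involve no closed components, so each changes $\ell(W)$ and the map of $W$ by the same sign. Define $\ell_0$ in the same way, for the annuli embedded disjointly in the plane. Tensoring the homology of $D(\tau)$ with the line $\Hom(\ell(\tau),\ell_0(\tau))$ then gives a functor $G$ on cobordisms up to isotopy.

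For a cobordism inside the boxes, both $\ell(W)$ and $\ell_0(W)$ are computed by decorating every component with a Lee idempotent $\frac12(1\pm X)$. The sign is the same in both cases, because all cables in $D(\tau)$ are even and so the two shadings agree in the boxes. If $W$ has equal source and target, the local relations reduce the decorated cobordism to a multiple of the decorated identity. Hence, $\ell(W)=\ell_0(W)$ in that case. It follows that $\ell$ and $\ell_0$ are isomorphic as functors on cobordisms inside the boxes, proving the last assertion. Any instance of a local relation can be isotoped into a box, so $G$ respects the relations.
\end{proof}

Let $\cH=\bigotimes_j\cH_{n_j}$, with one variable $y_a$ for each sheet. Let $\cH'$ be a second copy of this algebra, with variables $y'_a$. Give the boundary of the $a^{\rm th}$ sheet the weight $y_a$, and give each component of $U$ lying in that sheet the weight $y'_a$. Let $C$ be the weighted complex of $D_T$ over $\cH\otimes\cH'[t]$. From now on, $\Gamma$ is the free group on the generators $\gamma_i$ of all the annuli.

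\begin{prop}\label{cable}
The group $\Gamma$ acts on $C$ up to homotopy. The generator $\gamma_i$ acts by a grading-preserving, $\cH'[t]$-linear map that is semilinear for the interchange of $y_i$ and $y_{i+1}$. Furthermore:
\begin{itemize}
\item[a)] All trivial factors of the homology of $C/(t,y')$ have degree at least $-m$.
\item[b)] On the homology of $C/(y,y')$, the operator $\gamma_i-1$ is a multiple of the map of the cobordism $E_i$.
\end{itemize}
\end{prop}

\begin{proof}
Define $\gamma_i$ by (\ref{gamma}). The third arrow is now a sequence of third Reidemeister moves carrying $\sigma_i$ along $\Lambda_j$, lifted by Lemma~\ref{lift}.

To prove (a), filter each complex in the sequence by the homological degree coming from the crossings in the boxes, the traveling crossing and the variables $y$. The unweighted differential of the remaining crossings preserves this degree. The weighted differential of the counted crossings raises it by 1, and the backward maps of the remaining crossings raise it by 2. The first page of the resulting spectral sequence is therefore $G$, at $t=0$, applied to the product of the weighted closures of the braids $\Theta$ over $\cH$.

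We claim that $\gamma_i$ acts on this page by $G$ of the annular operator. This is clear for the arrows of (\ref{gamma}) that take place in a box. The unweighted map of a third Reidemeister move is filtered with respect to the traveling crossing \cite{BN}. With a suitable sign, its associated graded map is the identity on the identity resolution. On the turnback resolution, it is a composite of second Reidemeister maps. The additional terms in the lift contain a weight and lower the homological degree of the traveling crossing by at most 1, so they raise the filtration. Thus, the third arrow induces the identity on the identity resolution, and a multiple of $G$ of the annular isotopy on the turnback resolution. The multiple is 1, since over $\C[t]$ both maps commute with the saddle between the two resolutions, which is nonzero on Lee homology. The claim follows.

Now filter $G$ by subfunctors, using the degree on $G(\tau)$ when $\tau$ has only essential circles and extending to sums of shifts of these. The successive quotients factor through a product of Temperley--Lieb categories. By semisimplicity, the quotient of degree $q$ is a summand of a sum of copies of the annular functor, graded by $s+q$. By (\ref{bound}), it vanishes unless $q\ge-m$. Proposition~\ref{key} and the K\"unneth formula show that its homology has trivial factors only when $s=0$. This proves (a).

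For (b), draw $T$ instead as a blackboard cable with trivial braids in the boxes, by adding a negative kink to each $\Lambda_j$. Without weights, the filtration of this complex has just one step. The claim then shows that the corresponding operator is $1-G(E_i)$. Up to scalars, both operators are induced by the isotopy of $T$ that interchanges two adjacent components by a half turn. (A loop of closed braids in a solid torus is determined up to homotopy by its effect on one meridian disk, since configuration spaces of the disk are aspherical.) To compare the scalars, set $t=1$ and consider a Lee generator for which the components of each cable of $\Lambda$ are all parallel. It is annihilated by $E_i$. It is also fixed by $\gamma_i$, because only the identity resolutions of the boxes contribute to this eigenspace of the dots, and all leading coefficients are 1. Hence, the two operators agree.
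\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Sigma^+=\Sigma-\Int B^*$. This is a union of $n$ punctured sheets, so $\chi(\Sigma^+)=n-m$. The surfaces $e_1(\Sigma^+)$ and $e_2(\Sigma^+)$ lie in 4-balls bounded by $\partial B^*$, and both have boundary $T$. Giving the $a^{\rm th}$ sheet the weight $y_a$, we obtain classes $c_1,c_2$ in the homology of $C/(y-y')$. By Lemma~\ref{torsion}, we can choose their signs so that $\delta=c_1-c_2$ is $t$-torsion. Write $\bar\delta\in\Kh(T)$ for its reduction modulo $t$ and the weights.

We compute the degree of $\delta$. Since the orientations in each cable cancel, only the boxes contribute to the writhe of $D_T$. A negative full twist on $n_j$ strands with canceling orientations has writhe $n_j$. The classes $c_i$ have $j-i=n-m$, so $\delta$ has degree $-m$.

The remaining part $\Sigma^-=\Sigma\cap B^*$ is a cobordism from $T$ to $L$ that does not depend on the embedding. Let $x$ be any functional on $\Kh(L)$ supported in the bidegree of $[e_1\Sigma]$. In $\Sigma^-$, give the disks bounded by $U$ the weights $y'_a$, and give all other components weight 0. Composing the cobordism map with a cochain representing $x$ gives an $\cH'$-linear chain map
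$$\varphi\co C/(t)\to C/(t,y)\to\cH',$$
supported in degree $-m$. Let $\bar\varphi$ be the functional on $\Kh(T)$ obtained by also setting $y'=0$. Since $x$ is arbitrary, it suffices to prove that $\bar\varphi(\bar\delta)=0$.

Regard $C$ as a finitely generated, graded, free complex over $\cH'[t]$, and let $\varepsilon$ be a symmetrizer for it. We first claim that
\begin{equation}\label{sym}
\bar\varphi(\varepsilon\bar\delta)=\bar\varphi(\bar\delta).
\end{equation}
By Proposition~\ref{cable}(b), $\varepsilon-1$ acts on $\Kh(T)$ as a linear combination of nonempty products of the maps $E_i$. Insert such a product between $\Sigma^+$ and $\Sigma^-$. The first annulus joins two adjacent sheets, including their disks in $B^*$, to form a sphere. This sphere bounds the 3-ball between the two sheets, which is disjoint from the rest of the surface. The cobordism map is then 0 for either embedding, proving (\ref{sym}).

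Next, we extend $\varphi\varepsilon$ over $\C[t]$. Let $N$ be a minimal model over $\cH'[t]$ for the summand $\varepsilon C$. Its generators form a basis of $\varepsilon H(C/(t,y'))$, so they have degree at least $-m$ by Proposition~\ref{cable}(a). Restrict $\varphi$ to $N/(t)$, and extend it $t$-linearly to $N$ using these generators. If $g$ is a generator and $r\ge1$, the coefficient of $t^r$ in the boundary of $g$ has degree
$$\deg g-1+4r\ge-m+3,$$
so $\varphi$ annihilates it. The extension is therefore a chain map. Composing with the projection $C\to N$, we obtain an $\cH'[t]$-linear chain map $\Phi\co C\to\cH'[t]$ whose reduction modulo $t$ is homotopic to $\varphi\varepsilon$.

Finally, we make $\Phi$ linear over $\cH$ so that it can be evaluated on $\delta$. Let $\cH^*$ be the dual vector space of $\cH$, and define
$$\Phi'\co C\to\cH^*\otimes\cH'[t],\qquad\Phi'(c)(h)=\Phi(hc).$$
This is linear over $\cH\otimes\cH'[t]$. Dividing both sides by $(y-y')$ gives a chain map $C/(y-y')\to\cH^*[t]$. Its target has no $t$-torsion, so it annihilates $\delta$. On the other hand, $\varphi\varepsilon$ vanishes on $(y)C$, since each $\gamma_i$ preserves this submodule. Modulo $t$, the map $\Phi'$ is thus homotopic to $\alpha\otimes\varphi\varepsilon$, where $\alpha\in\cH^*$ is the augmentation. Each $y_a$ annihilates $\alpha$, so the value on $\delta$ reduces to $\bar\varphi(\varepsilon\bar\delta)\,\alpha$. Hence, $\bar\varphi(\varepsilon\bar\delta)=0$, and (\ref{sym}) completes the proof.
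\end{proof}

\end{document}
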